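# One Element at a Time: Near-Linear Approximation Schemes for Submodular and Supermodular Ratio Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many values of a supermodular function must one see to find a set whose average value $f(S)/|S|$ is nearly maximum? For the Densest Supermodular Set problem on $n$ elements, the known approximation schemes need about $n^2$ queries through cutting planes, or $n^3/\varepsilon^2$ through SuperGreedy++. We show that $O(n\log^2 n/\varepsilon^2)$ queries suffice with randomization and $\tilde O(n/\varepsilon^3)$ suffice deterministically. These bounds hold for arbitrary real values, involve no width parameter, and are optimal in $n$ up to logarithms. The same run approximates *every coordinate* of the minimum norm point of any monotone submodular or supermodular function within a factor $1\pm\varepsilon$.

We also obtain near-linear schemes for the unrestricted ratio problems and for the ratio of a supermodular function to a submodular one. Finally, for any submodular $f$ and most $\lambda$, the function $f(S)-\lambda|S|$ can be minimized exactly with $\tilde O(n^{4/3})$ queries.

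## 1 Introduction and Background

Let $V$ have $n\ge2$ elements. A function $f:2^V\to\mathbb R$ is submodular if the marginal $f(v\mid S)=f(S+v)-f(S)$ never increases as $S\subseteq V-v$ grows. It is supermodular if the marginals never decrease, and monotone if they are nonnegative. All our functions satisfy $f(\emptyset)=0$ and are given by value oracles. We study the following problems.

**Problem 1 (Densest Supermodular Set, DSS).** For monotone supermodular $f$, maximize $f(S)/|S|$ over nonempty $S$.

**Problem 2 (Unrestricted ratio problems, UDSS and USSS).** Maximize $f(S)/|S|$ for arbitrary supermodular $f$, or minimize it for arbitrary submodular $f$.

**Problem 3 (Minimum Norm Point, MNP).** Find the point of least Euclidean norm in the base polytope of $f$.

**Problem 4 (Submodular Function Minimization, SFM).** Minimize a submodular $f$ over all subsets of $V$.

DSS contains the densest subgraph problem and its hypergraph and $p$-mean versions. The coordinates of the minimum norm point are the densities in the dense decomposition of $f$.

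**Motivation.** Harb, Yassin and Chekuri [15] showed that these problems are equivalent when solved exactly. They also showed that Frank–Wolfe, the Fujishige–Wolfe algorithm and SuperGreedy++ approximate all of them, and they ran these universal solvers on very large inputs. The guarantees, however, are far from linear in $n$. It is natural to ask for a universal solver that provably scales.

**The cost of a pass.** SuperGreedy++ [7] extends Greedy++ [4] from graphs to DSS. It finds a $(1-\varepsilon)$-approximation in $O(\Delta_f\log n/(\lambda^*\varepsilon^2))$ passes, where $\Delta_f$ is the largest marginal and $\lambda^*$ is the optimum. The *width* $\Delta_f/\lambda^*$ can equal $n$, and a pass makes $\Theta(n^2)$ queries. The resulting cubic bound was recently used for densest subhypergraphs in a query model [1]. Convergence to the minimum norm point is known with additive Euclidean error [14, 15], which says little about small coordinates.

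**Other general tools.** Exact SFM takes $O(n^2\log n)$ queries [11], so binary search approximates DSS with $\tilde O(n^2)$. Axelrod, Liu and Sidford [3] minimize a submodular function with $\tilde O(n/\varepsilon^2)$ queries, up to $\varepsilon$ times its range. For $\lambda|S|-f(S)$ this error is of order $\varepsilon\lambda n$, which is too coarse when the densest set is small. Near-linear packing and covering schemes are known for matroids [6, 18], where all marginals are $0$ or $1$.

**Our Contributions.** We give a solver, LevelGreedy, that replaces each pass by the move of a single element.

1. **A width-free scheme.** For monotone functions it solves the ratio problems within $1\pm\varepsilon$ using $O(n\log^2n/\varepsilon^2)$ queries. The same run gives every density of the dense decomposition within $1\pm\varepsilon$, however widely the densities differ.
2. **A deterministic version** with $\tilde O(n/\varepsilon^3)$ queries.
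3. **Optimality in $n$.** Any constant approximation for DSS needs $\Omega(n)$ queries. Methods that see $f$ only through greedy vectors, such as Frank–Wolfe and Fujishige–Wolfe, need $\Omega(n/\log n)$ full iterations.
4. **Unrestricted and two-function ratios.** For UDSS and USSS we give a relative guarantee that is unaffected by adding $C|S|$ to $f$. Such shifts are what break the usual guarantee in [15, 16]. We also allow any monotone submodular denominator.
5. **Exact minimization.** After a random shift of the modular term, SFM takes $\tilde O(n^{4/3})$ queries.

**Remark on Scope and Related Work.** Our comparison with the minimum norm point follows Thorup's analysis of greedy tree packings [19]; see [2, 9] for matroids. Variable step sizes and the removal of satisfied constraints come from width-independent multiplicative weights [13], and random unit increments appear in [17]. Sampling a coordinate by binary search over telescoping sums is used in [3, 5]. Our deterministic counters are in the spirit of distributed threshold monitoring [8]. Fixing elements from estimates of the minimum norm point is known as screening [20].

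## 2 Preliminaries and Main Results

We assume exact real arithmetic. For a vector $x$, write $x(S)=\sum_{v\in S}x_v$. The base polytope of a submodular $f$ is
$$B(f)=\{x: x(S)\le f(S)\ \text{for all } S,\ \ x(V)=f(V)\}.$$
For supermodular $f$ the inequalities are reversed. The *greedy vector* of an ordering of $V$ gives each element its marginal with respect to its predecessors. It lies in $B(f)$ and agrees with $f$ on every prefix [10].

A *polymatroid* is a monotone submodular function. If $f$ is monotone supermodular, then $p(S)=f(V)-f(V\setminus S)$ is a polymatroid with $B(p)=B(f)$, and $f(S)=p(V)-p(V\setminus S)$. So polymatroids cover both monotone cases.

We allow weights $w_v>0$ and put $W=\max_v w_v/\min_v w_v$. Let $x^*$ minimize $\sum_v x_v^2/w_v$ over the base polytope. We call $\rho_v=x_v^*/w_v$ the *density* of $v$. For unit weights, $\rho=x^*$ is the minimum norm point.

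**Lemma 1 (Fujishige [12]).** Let $f$ be submodular and $\lambda\in\mathbb R$. Both $A=\{v:\rho_v<\lambda\}$ and $A=\{v:\rho_v\le\lambda\}$ satisfy $x^*(A)=f(A)$. They are the smallest and the largest minimizer of $f(S)-\lambda w(S)$.

In particular, for a polymatroid $p$,
$$\rho_{\min}=\min_{S\ne\emptyset}\frac{p(S)}{w(S)},\qquad \rho_{\max}=\max_{S\neq\emptyset}\frac{p(V)-p(V\setminus S)}{w(S)}.$$

Below, $0<\varepsilon<1$. Randomized algorithms fail with probability at most $\delta$, and their query bounds are in expectation. The notation $\tilde O$ hides polylogarithmic factors in the parameters of the statement.

**Theorem 2 (Main theorem).** Given a real-valued polymatroid $p$ and weights $w$, LevelGreedy returns a vector $\hat\rho$ and nonempty sets $S^-,S^+$ such that
$$(1-\varepsilon)\rho_v\le\hat\rho_v\le(1+\varepsilon)\rho_v\quad\text{for every }v\in V,$$
$$\frac{p(S^-)}{w(S^-)}\le(1+\varepsilon)\rho_{\min},\qquad \frac{p(V)-p(V\setminus S^+)}{w(S^+)}\ge(1-\varepsilon)\rho_{\max}.$$
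The randomized version makes $O(n\varepsilon^{-2}\log(nW)\log(nW/\delta))$ queries. The deterministic version makes $O(n\varepsilon^{-3}\log^5(nW/\varepsilon))$ queries.

Apart from singletons, every queried set is a prefix of one maintained list. The remaining work is $\tilde O(1)$ operations per query.

With unit weights, $S^+$ solves DSS. With $p(S)=|N(S)|$, the set $S^-$ solves the Heavy Nodes in a Small Neighborhood problem studied in [15].

**Theorem 3 (Lower bound).** Fix $\alpha\ge1$. An algorithm that $\alpha$-approximates DSS with probability $1/2$ needs $\Omega(n)$ value queries. If it accesses $f$ only through greedy vectors, it needs $\Omega(n/\log n)$ of them.

For an unrestricted $f$, let $m_v$ be the smallest marginal of $v$. Thus $m_v=f(\{v\})$ for supermodular $f$, and $m_v=f(v\mid V-v)$ for submodular $f$. The function $f_0(S)=f(S)-m(S)$ is monotone, and it does not change when a modular function is added to $f$.

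**Theorem 4 (UDSS and USSS).** Let $f$ be integer-valued with $|f|\le M$. With $\tilde O(n/\varepsilon^2)$ randomized or $\tilde O(n/\varepsilon^3)$ deterministic queries, one finds a nonempty $S$ such that for every nonempty $T$,
$$\frac{f(S)}{|S|}\ge\frac{f(T)-\varepsilon f_0(T)}{|T|}\ \ \text{if $f$ is supermodular},\qquad \frac{f(S)}{|S|}\le\frac{f(T)+\varepsilon f_0(T)}{|T|}\ \ \text{if $f$ is submodular}.$$

For Anchored Densest Subgraph [15, 16], $f_0(T)=2|E(T)|$. The loss is therefore at most $\varepsilon$ times the average degree inside an optimal set, whatever the vertex penalties are.

**Theorem 5 (Exact SFM).** Let $f$ be real-valued and submodular, with minimum norm point $x^*$. Put
$$\Delta=\max_v\big(f(\{v\})-f(v\mid V-v)\big),\qquad N(\gamma)=|\{v:|x_v^*|\le\gamma\Delta\}|,$$
and assume $\Delta>0$.

1. For every integer $k\ge0$, an exact minimizer can be found with
$$\tilde O\Big(n+\sum_{i<k}4^iN(2^{-i})+N(2^{-k})^2\Big)$$
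queries. Here $\tilde O$ also hides powers of $k$.
2. Let $I$ be any interval of length $\sigma\Delta$, where $0<\sigma\le1$. For at least $90\%$ of the values $\lambda\in I$, an exact minimizer of $f(S)-\lambda|S|$ can be found with $\tilde O((n/\sigma)^{4/3})$ queries.

Both parts hold deterministically with $8^i$ in place of $4^i$ and $3/2$ in place of $4/3$.

**Theorem 6 (Submodular denominators).** Let $f$ be monotone supermodular and $c$ be monotone submodular. Suppose both take integer values in $[0,M]$ and $c(\{v\})\ge1$ for all $v$. A randomized algorithm maximizes $f(S)/c(S)$ within a factor $1-\varepsilon$ using $\tilde O(n/\varepsilon^2)$ queries.

Section 3 proves Theorem 2 from four lemmas. The remaining proofs are in the appendix.

## 3 LevelGreedy as a Universal Solver

By Lemma 1, $\rho_v=0$ exactly when $p(\{v\})=0$. Such an element can serve as $S^-$, and removing it changes no other density. If every element is of this kind, there is nothing more to do. We therefore assume that all densities are positive.

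Set
$$\eta=\varepsilon/10,\qquad K=\big\lceil\eta^{-2}\ln(4n^2W/\delta)\big\rceil,$$
with $\delta=1$ in the deterministic version.

**The algorithm.** Each element has a *level* $\ell_v\in\{0,\dots,K\}$, initially $0$. Elements are listed by increasing level. Ties are broken by one fixed order that sorts them by weight. Let $g\ge0$ be the greedy vector of the current list. The algorithm does not maintain $g$ explicitly.

The process runs in simulated continuous time. An element below level $K$ is *active*. It is *promoted* by one level according to one of two rules.

* **Random rule.** Element $v$ is promoted at Poisson rate $g_v/w_v$.
* **Deterministic rule.** The *charge* $q_v$ is the integral of $g_v/w_v$ since $v$ entered its level. Element $v$ is promoted at some moment when $q_v\ge1$, and before $q_v$ exceeds $1+\eta$.

An element *retires* when it reaches level $K$. If this happens at time $t_v$, we output $\hat\rho_v=K/t_v$.

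Let $L_j=\{v:\ell_v<j\}$ for $0\le j\le K$. We let $S^-$ be the best nonempty $L_j$ seen during the run, and $S^+$ the best nonempty $V\setminus L_j$. A promotion changes only one $L_j$, so tracking them costs one query per promotion.

While any element is active, the first element of the list has positive rate. Hence the run ends after exactly $nK$ promotions. Both rules can be implemented cheaply.

**Lemma 7.** The random rule can be simulated with $O(nK\log(nW))$ expected queries.

**Lemma 8.** The deterministic rule can be implemented with $O(nK\eta^{-1}\log^3n\log(nW/\eta))$ queries.

**Why retirement times reveal densities.** Call a set $U$ *$\lambda$-light* if, at all times and for all $j$,
$$g(U\setminus L_j)\le\lambda\, w(U\setminus L_j).$$
Call it *$\lambda$-heavy* if, at all times and for all $j$,
$$g(U\cap L_j)\ge\lambda\, w(U\cap L_j).$$

**Lemma 9.** In every run, $\{v:\rho_v\le\lambda\}$ is $\lambda$-light and $\{v:\rho_v\ge\lambda\}$ is $\lambda$-heavy.

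*Proof.* Let $L=L_j$, and let $A$ be either set from Lemma 1. Since $g(L)=p(L)$ and $x^*(A)=p(A)$, submodularity gives
$$p(L\cup A)+p(L\cap A)\le g(L)+x^*(A).$$
The left side is at least $g(L\cup A)+x^*(L\cap A)$. Hence $g(A\setminus L)\le x^*(A\setminus L)$, and taking $A=\{\rho\le\lambda\}$ proves the first claim.

The left side is also at least $x^*(L\cup A)+g(L\cap A)$. Hence $g(L\setminus A)\ge x^*(L\setminus A)$, and taking $A=\{\rho<\lambda\}$ proves the second. ∎

**Lemma 10.** Fix $U\subseteq V$ and $\lambda>0$. Each event below has probability at most $\delta/(4n)$ under the random rule and is impossible under the deterministic rule.

1. $U$ is $\lambda$-light, and some element of $U$ retires by time $(1-3\eta)K/\lambda$.
2. $U$ is $\lambda$-heavy, and some element of $U$ is still active at time $(1+3\eta)K/\lambda$.

*Proof of Theorem 2.* We exclude at most $2n+2\le4n$ events of Lemma 10. For each $v$, apply it to the two sets of Lemma 9 with $\lambda=\rho_v$. This gives
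$$(1-3\eta)K/\rho_v<t_v\le(1+3\eta)K/\rho_v, \tag{1}$$
which proves the claim about $\hat\rho$.

If $S^+$ fails its guarantee, then $V$ is $\lambda$-light for $\lambda=(1-\varepsilon)\rho_{\max}$. No element then retires by time $(1-3\eta)K/\lambda$. This time exceeds $(1+3\eta)K/\rho_{\max}$, contradicting (1).

If $S^-$ fails its guarantee, then $V$ is $\lambda$-heavy for $\lambda=(1+\varepsilon)\rho_{\min}$. Every element then retires by time $(1+3\eta)K/\lambda$. This time is less than $(1-3\eta)K/\rho_{\min}$, again contradicting (1).

Lemmas 7 and 8 give the query bounds. ∎

**Conclusion and Limitations.** For fixed $\varepsilon$, the query complexity of DSS is $\tilde\Theta(n)$, even for deterministic algorithms, and the whole dense decomposition can be approximated within the same bound. We do not claim that the dependence on $\varepsilon$ is optimal. We also do not improve the worst case of exact SFM, since Theorem 5 gives no gain when most coordinates of $x^*$ are zero. Theorems 4 and 6 depend polylogarithmically on $M$. We have not evaluated the algorithms experimentally.

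## Appendix A: Proofs for Section 3

A promotion moves one element later in the list. Every other element either keeps its predecessors or loses one. This gives two facts.

* **(F1)** While $u$ stays at one level, $g_u$ never decreases.
* **(F2)** A promotion from level $j$ changes $g_u$ only for elements $u$ at levels $j$ and $j+1$.

Let $\omega_i=2^i\min_vw_v$. *Class* $i$ consists of the elements with $\omega_i\le w_v<2\omega_i$. A *cell* is the set of elements of one class at one level below $K$. Cells are intervals of the list, and the sum of $g$ over any interval costs two queries.

### A.1 Proof of Lemma 7

Maintain $g(C)$ for every cell $C$. A cell of class $i$ issues proposals at Poisson rate $g(C)/\omega_i$.

On a proposal, draw a uniform number between the values of $p$ on the two prefixes that delimit $C$. Prefix values are nondecreasing, so binary search finds the first prefix that reaches this number with $O(\log n)$ queries. Its last element is $v$ with probability $g_v/g(C)$. Promote $v$ with probability $\omega_i/w_v>1/2$.

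The resulting promotion rate is exactly $g_v/w_v$, and the expected number of proposals is at most $2nK$. By (F2), each promotion requires updating only $O(1+\log W)$ cells. ∎

### A.2 Proof of Lemma 8

One promotion can raise many marginals, so we cannot keep them all current. Instead we keep old values, which are lower bounds by (F1). We examine a group of elements only when its total error has accumulated for long enough.

Set
$$h=\lceil\log_2n\rceil,\qquad \beta=\frac{\eta}{5h},\qquad R=2nKW,\qquad \theta=\frac{\beta}{1+\log_{1+\beta}(R/\beta)}.$$

**Stored values.** For each level $j<K$ and class $i$, take a binary tree of depth at most $h$ whose leaves are the elements of class $i$ in the fixed order. Every internal node has two children. For a node $I$, let $V(I)$ be the set of elements below $I$ that are currently at level $j$. This set is an interval of the list.

Node $I$ stores a number $G(I)$. To *read* $I$ is to set $G(I)=g(V(I))$, at a cost of two queries. Initially all stored values are correct, which costs $O(n)$ queries. For an internal node $I$ with children $I_0,I_1$, put
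$$D(I)=G(I)-G(I_0)-G(I_1).$$
The *meter* of $I$ integrates $D(I)$ over time.

To *refresh* a node, read the root. Then, for each internal node on the path from the root to that node inclusive, read both children and reset its meter to zero. A refresh costs $O(h)$ queries.

**Events.** There are two kinds of event. Simultaneous events are processed one at a time.

* **Alarm.** When the meter of a node $I$ of class $i$ reaches $\theta\omega_i$, refresh $I$.
* **Promotion.** Let $G(u)$ be the value stored at the leaf of $u$ in its current level. Promote $u$ when the integral of $G(u)/w_u$ over its current stay reaches $1$. Then refresh its leaf at the old and the new level, and read all roots of these two levels. Level $K$ is skipped.

All stored values are constant between events, so a priority queue finds the next event without queries. A refreshed internal node has $D(I)=0$ until the next promotion. Hence there are finitely many events.

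**Stored values are lower bounds.** For $u\in V(I)$, let $g_u^I$ be the value of $g_u$ when $I$ was last read. Whenever $V(I)$ changes, $I$ and its children are read. Whenever a child is read, so is its parent. If $J$ is the child of $I$ containing $u$, then (F1) gives
$$d_u(I):=g_u^I-g_u^J\ge0.$$
By (F2), $g_u^{\mathrm{root}}$ equals the current $g_u$. Therefore
$$D(I)=\sum_{u\in V(I)}d_u(I),\qquad g_u-G(u)=\sum_{I\text{ above }u}d_u(I). \tag{2}$$
In particular $G(u)\le g_u$, so $q_u\ge1$ at every promotion.

**The unseen charge is small.** Suppose no charge has exceeded $2$ up to time $t$. Consider an element $u$ that stays at one level during $[s,t]$. We claim that
$$H:=\frac1{w_u}\int_s^t\big(g_u-G(u)\big)\,d\tau\le4h\beta<\eta. \tag{3}$$

Write $r=g_u/w_u$, which is nondecreasing during the stay. If the charge of $u$ never reaches $\beta$, then (3) is immediate. Otherwise let $s_1$ be the first time it does. From then on, $r\ge\beta/(s_1-s)\ge\beta/s_1$.

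We also need an upper bound on $r$. The active elements have total marginal $g(L_K)=p(L_K)$, which never increases. Each element has at most $K$ stays, each of charge at most $2$. So at any time $\tau\le t$,
$$\tau\,g_u\le\tau\,p(L_K)\le\int_0^\tau g(L_K)\le2K\,w(V).$$
Together, these bounds give
$$\beta/s_1\le r\le R/s_1\qquad\text{on }[s_1,t]. \tag{4}$$

Fix an internal node $I$ above $u$, and cut $[s_1,t]$ into pieces at the resets of its meter. By (2) and the alarm rule, every piece contributes at most $\theta$ to $\int d_u(I)/w_u$.

Each piece except the first starts with a reset. If $r_0$ is the value of $r$ at that reset, then $d_u(I)/w_u\le r-r_0$ throughout the piece. There are two cases.

* If $r\le(1+\beta)r_0$ throughout the piece, it contributes at most $\beta\int r$. All such pieces together contribute at most $2\beta$.
* Otherwise $r$ grows by a factor of more than $1+\beta$. By (4), this happens in at most $\log_{1+\beta}(R/\beta)$ pieces.

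Thus $I$ contributes at most $2\beta+\theta(1+\log_{1+\beta}(R/\beta))=3\beta$. There are at most $h$ such nodes, and the interval $[s,s_1]$ contributes at most $\beta$ to $H$. This proves (3).

The promotion rule ensures $q_u\le1+H$. If some charge reached $1+\eta$, applying (3) at the first such time would give a contradiction. So the deterministic rule is obeyed, and (3) holds for every stay.

**Cost.** Each alarm at a node $I$ of class $i$ uses up $\theta$ of the integral $\int D(I)/\omega_i$. There are $nK$ stays, and $w_u<2\omega_i$. By (2) and (3), these integrals sum to at most $2\eta nK$ over all nodes. The number of alarms is therefore at most
$$2\eta nK/\theta=O\big(nKh^2\eta^{-1}\log(nW/\eta)\big).$$
Each alarm costs $O(h)$ queries, and each promotion costs $O(h+\log W)$. ∎

### A.3 Proof of Lemma 10

A nonnegative nondecreasing function of the level is a nonnegative combination of the indicators of the sets $V\setminus L_j$. A nonincreasing function that vanishes at level $K$ is such a combination of the indicators of the sets $L_j$. So the inequalities defining lightness and heaviness imply, respectively,
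$$\sum_{v\in U}(1+\eta)^{\ell_v}g_v\le\lambda\sum_{v\in U}(1+\eta)^{\ell_v}w_v, \tag{5}$$
$$\sum_{v\in U\cap L_K}(1-\eta)^{\ell_v}g_v\ge\lambda\sum_{v\in U\cap L_K}(1-\eta)^{\ell_v}w_v. \tag{6}$$

Put $T_\pm=(1\pm3\eta)K/\lambda$. For $\eta\le1/10$ we have
$$\ln(1+\eta)\ge\eta-\eta^2,\qquad -\ln(1-\eta)\le\eta+0.6\eta^2,\qquad \frac{1+3\eta}{1+\eta}\ge1+1.8\eta.$$
Hence both numbers
$$P_-=nW\,e^{\eta\lambda T_-}(1+\eta)^{-K},\qquad P_+=nW\,e^{-\eta\lambda T_+/(1+\eta)}(1-\eta)^{-K}$$
are at most $nWe^{-\eta^2K}\le\delta/(4n)<1$.

**Random rule.** Define
$$\Phi=\sum_{v\in U}w_v(1+\eta)^{\ell_v},\qquad \Psi=\sum_{v\in U\cap L_K}w_v(1-\eta)^{\ell_v}.$$
While (5) holds, the drift of $\Phi$ is at most $\eta\lambda\Phi$. So $e^{-\eta\lambda t}\Phi$, stopped when (5) first fails, is a nonnegative supermartingale that starts at $w(U)$. In event 1 it is never stopped, and $\Phi(T_-)\ge(1+\eta)^K\min_vw_v$. Markov's inequality bounds the probability by $P_-$.

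While (6) holds, the drift of $\Psi$ is at most $-\eta\lambda\Psi$. In event 2, $\Psi(T_+)\ge(1-\eta)^K\min_vw_v$. The same argument bounds the probability by $P_+$.

**Deterministic rule.** Put $q_v=0$ for retired elements, and define
$$\Phi=\sum_{v\in U}w_v(1+\eta)^{\ell_v}\big(1+\eta\min\{q_v,1\}\big),\qquad \Psi=\sum_{v\in U\cap L_K}w_v(1-\eta)^{\ell_v}\Big(1-\frac{\eta q_v}{1+\eta}\Big).$$
Since $1\le q_v\le1+\eta$ at a promotion, promotions leave $\Phi$ unchanged and do not increase $\Psi$. Between promotions, (5) gives $\Phi'\le\eta\lambda\Phi$, and (6) gives $\Psi'\le-\eta\lambda\Psi/(1+\eta)$.

The two events force the same lower bounds on $\Phi(T_-)$ and $\Psi(T_+)$ as before. They would therefore imply $P_-\ge1$ and $P_+\ge1$, respectively. ∎

## Appendix B: Proof of Theorem 3

Let $k=\lfloor n/(2\alpha)\rfloor$, and let $A$ be a uniformly random $k$-subset of $V$. Put $f(S)=1$ if $A\subseteq S$, and $f(S)=0$ otherwise. This function is monotone and supermodular, and its optimum density is $1/k$.

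An $\alpha$-approximate set contains $A$ and has size at most $n/2$. Any fixed set of that size contains $A$ with probability at most $2^{-k}$.

Fix the random choices of the algorithm. After $q$ value queries it has at most $2^q$ possible outputs, so it succeeds with probability at most $2^{q-k}$. Every greedy vector of $f$ is a unit vector, so with $q$ greedy vectors the success probability is at most $n^q2^{-k}$. Both bounds follow. ∎

## Appendix C: Proof of Theorem 4

Let $Q=\lceil2n/\varepsilon\rceil$. We binary search over values $\lambda$ that are multiples of $1/Q$. At each value we call Theorem 2 on $f_0$, with accuracy $\varepsilon/2$ and weights $w_v=\lambda-m_v$. Positive weights lie between $1/Q$ and $O(M)$, so $W=O(MQ)$. There are $O(\log(MQ))$ calls.

We return the better of the set found and the best singleton. If $f_0(T)=0$, then $f(T)=\sum_{v\in T}f(\{v\})$, so the singleton is at least as good as $T$. It remains to consider $T$ with $f_0(T)\ge1$. For these,
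$$1/Q\le\varepsilon f_0(T)/(2|T|). \tag{7}$$

**Supermodular case.** Say that $\lambda$ succeeds if we find a nonempty $S$ with $f(S)\ge\lambda|S|$, or equivalently $f_0(S)\ge w(S)$. The value $\max_vm_v$ succeeds through a singleton, and $M+1$ fails. Between them all weights are positive.

If $\lambda|T|\le f(T)-\frac\varepsilon2f_0(T)$, then $(1-\frac\varepsilon2)f_0(T)\ge w(T)$, so $S^+$ makes $\lambda$ succeed. Binary search finds a successful $\lambda$ such that $\lambda+1/Q$ fails. Hence
$$\lambda+\frac1Q>\frac{f(T)-\frac\varepsilon2f_0(T)}{|T|},$$
and (7) finishes this case.

**Submodular case.** Now success means $f(S)\le\lambda|S|$. The value $M$ succeeds through any singleton, and $-M-1$ fails. We run the algorithm on $V_\lambda=\{v:w_v>0\}$ and declare failure if this set is empty.

Suppose $\lambda|T|>f(T)+\frac\varepsilon2f_0(T)$, and let $T'=T\cap V_\lambda$. Since $f_0$ is monotone,
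$$(1+\tfrac\varepsilon2)f_0(T')\le(1+\tfrac\varepsilon2)f_0(T)<w(T)\le w(T').$$
So $T'$ is nonempty, and $S^-$ makes $\lambda$ succeed. Binary search finds a successful $\lambda$ such that $\lambda-1/Q$ fails, and (7) again finishes the proof. ∎

## Appendix D: Proof of Theorem 5

All weights here are $1$. We first show that fixing elements correctly never moves the remaining coordinates closer to zero.

**Lemma 11.** Let $C\subseteq\{v:x_v^*<0\}$ and $D\subseteq\{v:x_v^*>0\}$. Define $f'(S)=f(S\cup C)-f(C)$ on $V\setminus(C\cup D)$, and let $x'$ be its minimum norm point. Then the minimizers of $f$ are the sets $C\cup S$ with $S$ minimizing $f'$. Moreover, $|x'_v|\ge|x^*_v|$ for every remaining $v$.

*Proof.* The first claim follows from Lemma 1. For the second, put $\mu=x_v^*$ and $f_\mu(S)=f(S)-\mu|S|$. There is nothing to prove if $\mu=0$.

Suppose $\mu<0$. The set $A=\{x^*\le\mu\}$ minimizes $f_\mu$ and avoids $D$. The set $B=C\cup\{x'\le\mu\}$ is the largest minimizer of $f_\mu$ among sets between $C$ and $V\setminus D$. Submodularity gives $f_\mu(A\cup B)\le f_\mu(B)$. Hence $A\subseteq B$, and $x'_v\le\mu$.

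Suppose $\mu>0$. The set $A=\{x^*<\mu\}$ minimizes $f_\mu$ and contains $C$. The set $B=C\cup\{x'<\mu\}$ is the smallest minimizer between $C$ and $V\setminus D$. Now $f_\mu(A\cap B)\le f_\mu(B)$. Hence $B\subseteq A$, and $x'_v\ge\mu$. ∎

**Part 1.** We have $f(v\mid V-v)\le x_v^*\le f(\{v\})$. Contract every $v$ with $f(\{v\})<0$, and delete every $v$ with $f(v\mid V-v)>0$. All marginals of the survivors lie in $[-\Delta,\Delta]$, so at most $N(1)$ elements survive.

Now perform stages $i=1,\dots,k$. Let $f'$ be the current function and $x'$ its minimum norm point. The function $f'(S)+\Delta|S|$ is a polymatroid whose densities $x'_v+\Delta$ lie in $[0,2\Delta]$. Theorem 2 with $\varepsilon=2^{-i-2}$ estimates each $x'_v$ within $2^{-i-1}\Delta$. Contract the elements whose estimate is below $-2^{-i-1}\Delta$, and delete those whose estimate is above $2^{-i-1}\Delta$.

By Lemma 11, each survivor satisfies $|x_v^*|\le|x'_v|\le2^{-i}\Delta$. So at most $N(2^{-i})$ elements survive stage $i$. The stage costs $\tilde O(4^iN(2^{-i+1}))$ queries, or $\tilde O(8^iN(2^{-i+1}))$ deterministically.

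Finish with the deterministic algorithm of Ene and Nguyen [11]. It minimizes a real-valued submodular function on $r$ elements with $O(r^2\log r)$ queries in strongly polynomial time.

**Part 2.** Subtracting $\lambda|S|$ leaves $\Delta$ unchanged and subtracts $\lambda$ from each coordinate of $x^*$. Let $\lambda$ be uniform in $I$, and put $\nu=n/\sigma$. The shifted function satisfies $\mathbb E\,N(\gamma)\le2\gamma\nu$. By Markov's inequality, with probability at least $0.9$ both
$$\sum_{i<k}4^iN(2^{-i})\le40\,\nu2^k\qquad\text{and}\qquad N(2^{-k})\le40\,\nu2^{-k}.$$
Taking $2^k=\Theta(\nu^{1/3})$ gives $\tilde O(\nu^{4/3})$ queries. In the deterministic case the sum is $O(\nu4^k)$, and $2^k=\Theta(\nu^{1/4})$ gives $\tilde O(\nu^{3/2})$. ∎

## Appendix E: Proof of Theorem 6

Assume $f(V)>0$, so that the optimum $\lambda^*$ lies in $[1/M,M]$. For $\lambda\in[1/(2M),2M]$ we give a test that either returns a set with $f(S)>\lambda c(S)$ or gives up. If $\lambda^*\ge(1+\varepsilon)\lambda$, it gives up with probability at most $\delta$.

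Binary search over the values $(1+\varepsilon)^i/(2M)$ then finds a set of ratio at least $\lambda^*/(1+\varepsilon)^2$. Rescaling $\varepsilon$ and $\delta$ proves the theorem.

There is now no given weight to serve as an element's step size, so each element finds its own by doubling. For a sufficiently large constant $C$, set
$$\eta=\frac{\varepsilon}{60},\quad \kappa=\Big\lceil C\log\frac{nM}{\varepsilon\delta}\Big\rceil,\quad Z=\frac2\eta\ln\frac{4n2^\kappa}{\delta},\quad K=\Big\lceil\frac Z\eta\Big\rceil,\quad s_e=2^{e+4-\kappa}M^2.$$
The choice of $C$ ensures that $16nZs_0<\varepsilon/(4M)$.

**The test.** Each element has an integer height $z_v$ and an epoch $e\in\{0,\dots,\kappa-1\}$, both initially $0$. List the elements by decreasing height, breaking ties by epoch and then by index. Let $a$ and $b$ be the greedy vectors of $f$ and $\lambda c$ for this list.

In epoch $e$, element $v$ steps up at rate $a_v/s_e$ and down at rate $(1+\eta)b_v/s_e$. After $K$ steps it enters its next epoch, and its height returns to $0$.

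Return as soon as some set $\{z\ge j\}$ has $f>\lambda c$. Give up at time $1$, or when some element completes all $\kappa$ epochs.

**Cost.** There are at most $n\kappa K$ steps. Simulate them as in Lemma 7, with one cell for each height and epoch. An ordinary step costs $O(\kappa)$ queries. A return to height $0$ affects $O(K\kappa)$ cells, but it happens only once per $K$ steps of that element. The total is $O(n\kappa^2K)=O(n\kappa^3/\varepsilon^2)$.

**Three estimates.** Let $N^+_{v,e}$ and $N^-_{v,e}$ count the up and down steps that $v$ has made so far in epoch $e$. Let $\Lambda^\pm_{v,e}$ be the integrals of the corresponding rates. Consider
$$\Phi=\sum_v\sum_{e<\kappa}s_e(1+\eta)^{N^+_{v,e}-N^-_{v,e}}.$$
Its drift is $\eta\sum_v(1+\eta)^{z_v}(a_v-b_v)$. Until the test stops, every set $S=\{z\ge j\}$ has $a(S)\le b(S)$, so the drift is nonpositive. Thus $\Phi$ is a nonnegative supermartingale with $\Phi(0)\le n2^\kappa s_0$.

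For each $v$ and $e$, the processes
$$(1-\eta)^{N^+_{v,e}}\exp(\eta\Lambda^+_{v,e})\qquad\text{and}\qquad(1+\eta)^{N^-_{v,e}}\exp(-\eta\Lambda^-_{v,e})$$
are nonnegative martingales that start at $1$. Apply the maximal inequality to these processes and to $\Phi$, and take a union bound. With probability at least $1-\delta$, the following hold for all $v,e$ throughout the test:
$$N^+_{v,e}-N^-_{v,e}\le Z,\qquad \Lambda^+_{v,e}\le(1+\eta)N^+_{v,e}+Z,\qquad \Lambda^-_{v,e}\ge(1-\eta)N^-_{v,e}-Z. \tag{8}$$
Assume (8) and $\lambda^*\ge(1+\varepsilon)\lambda$. We show that the test does not give up.

**No element runs out of epochs.** In a completed epoch, (8) gives $\Lambda^-_{v,e}\ge(1-\eta)(K-Z)/2-Z\ge1$. Also $s_e\Lambda^-_{v,e}\le(1+\eta)\lambda M\le4M^2$, since the test lasts at most unit time. As $s_{\kappa-1}=8M^2$, the last epoch is never completed.

**The test returns before time $1$.** Suppose it does not. Fix $v$ and let $e$ be its epoch at time $1$. Put
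$$Y^\pm=\sum_{i\le e}s_iN^\pm_{v,i},\qquad X=Zs_e.$$
Multiplying (8) by $s_i$ and summing over $i\le e$ gives
$$Y^+\le Y^-+2X,\qquad \int_0^1a_v\le(1+\eta)Y^++2X,\qquad (1+\eta)\int_0^1b_v\ge(1-\eta)Y^--2X.$$

The completed epochs give $Y^++Y^-\ge K(s_e-s_0)$. Hence $X\le Zs_0+\eta(2Y^-+2X)$, and so $X\le2Zs_0+3\eta Y^-$. Substituting,
$$\int_0^1a_v\le(1+16\eta)Y^-+10Zs_0,\qquad (1+\eta)\int_0^1b_v\ge(1-7\eta)Y^--4Zs_0.$$
Since $\eta=\varepsilon/60$, eliminating $Y^-$ yields
$$\int_0^1a_v\le\Big(1+\frac\varepsilon2\Big)\int_0^1b_v+16Zs_0.$$

Sum this over an optimal set $S^*$. At all times $a(S^*)\ge f(S^*)$ and $b(S^*)\le\lambda c(S^*)$. Also $\lambda c(S^*)\ge1/(2M)$. Therefore
$$f(S^*)\le\Big(1+\frac\varepsilon2\Big)\lambda c(S^*)+16nZs_0<(1+\varepsilon)\lambda c(S^*),$$
contradicting $\lambda^*\ge(1+\varepsilon)\lambda$. ∎
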